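\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\dS}{{\mathbb S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cB}{{\cal B}}
\newcommand{\ep}{\hfill{\vrule height 8pt width 6pt depth 0pt}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Nearly Linear Growth of the Localization Length\\ in the Critical Chalker--Coddington Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

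\begin{abstract}
Numerical work identifies the quantum Hall transition of the Chalker--Coddington network as the point where the localization length $\xi_M$ on a cylinder of perimeter $2M$ grows in proportion to $M$. We prove that $\xi_M\ge cM/(\log M)^3$ at the self-dual point. For arbitrary parameters, either this bound holds, or $\xi_M$ is bounded and the planar model is dynamically localized. In the first case, with high probability, no normalized eigenvector on a square torus of side $2M$ has an entry smaller than $\exp(-C(\log M)^4)$. The proofs treat the logarithm of the Green function as a first passage metric.
\end{abstract}

\section{Introduction}

Let $r,t>0$ satisfy $r^2+t^2=1$. On $l^2(\bZ^2)$, with canonical basis $(e_\mu)$, define a unitary operator $\dS$ by
\begin{equation}\label{eq:S}
\begin{aligned}
\dS e_{2j,2k}&=t\,e_{2j+1,2k}+r\,e_{2j,2k+1},\\
\dS e_{2j+1,2k+1}&=-r\,e_{2j+1,2k}+t\,e_{2j,2k+1},\\
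\dS e_{2j+2,2k+1}&=t\,e_{2j+2,2k+2}+r\,e_{2j+1,2k+1},\\
\dS e_{2j+1,2k+2}&=-r\,e_{2j+2,2k+2}+t\,e_{2j+1,2k+1}.
\end{aligned}
\end{equation}
Let the phases $\omega_\mu$ be independent and uniform on the unit circle $\bT$, and set
\[U:=D\,\dS,\qquad De_\mu:=\omega_\mu e_\mu .\]
This is the Chalker--Coddington model \cite{cc}, in the reduced form of \cite[Section 4]{abj1}. The same formulas define $U$ on the cylinder $\bZ\times\bZ_{2M}$ and on the torus $\bZ_{2L}\times\bZ_{2M}$, where $L,M\ge2$.

On the cylinder, a solution of $U\psi=\psi$ is propagated from column $0$ to column $2n$ by a $2M\times2M$ transfer matrix $\Phi_n$. Its Lyapunov exponents, per unit of $n$, are $\pm\lambda_1,\dots,\pm\lambda_M$ with $\lambda_1\ge\dots\ge\lambda_M\ge0$. The localization length is $\xi_M:=1/\lambda_M$. For $z\in\bT$ the operators $zU$ and $U$ have the same law, so the choice of the eigenvalue $1$ is no restriction.

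Physically, the sites are pieces of the equipotential lines along which an electron drifts in a strong magnetic field. Each $2\times2$ block of $\dS$ describes tunneling at a saddle point of the potential. The transition between two Hall plateaus is expected at the self-dual point $t=r$. The evidence comes from finite size scaling \cite{cc,kok,so}: numerically, $\xi_M$ saturates when $t\ne r$, while $\xi_M/M$ tends to a positive constant when $t=r$.

Asch, Bourget and Joye \cite{abj1} proved that $\xi_M$ is finite and asked how it depends on $M$. Their Thouless formula gives a lower bound which does not grow with $M$. They later proved dynamical localization in the plane for small $rt$ \cite{abj2}, and the existence of currents at an interface between opposite chiralities \cite{abj3}. For random Landau Hamiltonians, a jump of the Hall conductance forces dynamical delocalization \cite{gks}. That result concerns disorder averaged moments, which rare samples may dominate, whereas $\xi_M$ describes typical samples. For upper bounds on localization lengths in other strip models see \cite{bgv,b,d}. Lower bounds of the right order are known for band matrices \cite{yy}, where the number of random couplings per site is a large parameter. Pure point spectrum for the planar Anderson model at all disorders was recently announced in \cite{o}, by an argument using time reversal symmetry. We know of no published lower bound on $\xi_M$ that diverges with $M$.

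Our main result is that
\begin{equation}\label{eq:main}
\xi_M\ \ge\ \frac{c\,M}{(\log M)^3}\qquad\text{for } t=r \text{ and all } M\ge2 .
\end{equation}
The power of $M$ is the predicted one. More generally we attach to $(r,t)$ a crossover length $\ell$, which is infinite for $t=r$, and prove in Theorem \ref{thm:xi} that
\[
\xi_M\ge \frac{c\min(M,\ell)}{(\log M)^3}\quad\text{for all }M,\qquad
\xi_M\le C\ell(\log \ell)^7\quad\text{for }M\ge C\ell(\log \ell)^7 .
\]
If $\ell<\infty$, the planar model is dynamically localized. Thus the growth of $\xi_M$ detects planar localization exactly, as the finite size scaling method assumes. We do not prove a matching upper bound at $t=r$, nor that $\ell<\infty$ for every $t\neq r$, and we do not determine the spectral type at $t=r$.

In Section \ref{sec:basic} we show that minus the logarithm of the Green function obeys an approximate triangle inequality. In Section \ref{sec:cross} we define $\ell$ and show that it is infinite at $t=r$. Section \ref{sec:torus} uses Reimer's inequality to exclude large cancellations. Section \ref{sec:green} contains the central estimate, a lower bound on all entries of the Green function. It plays the role of the Russo--Seymour--Welsh theorem of percolation, see \cite{kt}, although no positive association is available here. The consequences for $\xi_M$ and for eigenfunctions are drawn in Sections \ref{sec:xi} and \ref{sec:eig}.

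\section{Basic properties of the model}\label{sec:basic}

Constants $c,C>0$ may change from line to line and depend only on $\min(r,t)$. We write $|\cdot|$ for the maximum norm on $\bZ^2$, $\|\cdot\|$ for the Euclidean norm, and $B(x,n):=\{y:|y-x|\le n\}$. A \emph{path} is a finite nearest neighbor path. Its \emph{displacement} is its last point minus its first.

\subsection{Symmetries}

Write $x\to y$ if $\dS(y,x)\neq0$. These arrows form the Manhattan lattice: even rows point right, odd rows left, even columns up and odd columns down. We call the $2\times2$ blocks in (\ref{eq:S}) \emph{nodes}. Every site is an input of one node and an output of one node.

By a \emph{symmetry} we mean an element of the group generated by the translations in $(2\bZ)^2$ and the quarter turn about $(\frac12,-\frac12)$. Symmetries preserve the moduli $|\dS(y,x)|$ and act transitively on the sites.

Let $\dS'$ be a unitary whose entries have the same moduli as those of $\dS$. Working node by node one finds diagonal unitaries with $\dS'=D_1\dS D_2$. Hence $D\dS'$ has the law of $D_2^{-1}UD_2$. The joint law of the moduli of all Green functions below is therefore unchanged if $\dS'$ replaces $\dS$, and it is invariant under symmetries.

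\subsection{Green functions}

For a finite set of sites $\Lambda$, with indicator function $\chi_\Lambda$, define on $l^2(\Lambda)$
\[G_\Lambda:=(1-\chi_\Lambda U\chi_\Lambda)^{-1},\qquad d_\Lambda(x,y):=-\log|G_\Lambda(y,x)| .\]
The inverse exists almost surely, because the determinant is a polynomial in the phases with constant term $1$. For $x\in\Lambda$ and $y\notin\Lambda$, the \emph{exit amplitude} is
\[a_\Lambda(y,x):=(\dS G_\Lambda)(y,x).\]
These quantities depend only on the phases $\omega_\Lambda$ in $\Lambda$. For $E\subset\Lambda$ the resolvent identity gives
\begin{align}
G_\Lambda(b,x)&=\sum_{y\in\Lambda\setminus E}G_\Lambda(b,y)\,\omega_y\,a_E(y,x)&&(x\in E,\ b\notin E),\label{eq:first}\\
G_\Lambda(b,x)&=\sum_{y\in E,\ y'\in\Lambda\setminus E}G_E(b,y)\,U(y,y')\,G_\Lambda(y',x)&&(x\notin E,\ b\in E),\label{eq:last}\\
G_\Lambda(b,x)&=\big(G_\Lambda\,[U,\chi_E]\,G_\Lambda\big)(b,x)&&(x\in E,\ b\notin E).\label{eq:comm}
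\end{align}

The first item of the next lemma is the usual a priori bound of the fractional moment method \cite{am,hjs}. The second is a subharmonicity argument in the manner of Herman \cite{h}.

\begin{lemma}\label{lem:basic}
Let $x,y,z\in\Lambda$, $G=G_\Lambda$, $d=d_\Lambda$ and $u>0$.
\begin{enumerate}
\item $\bE\big(|G(y,x)|^{1/2}\,\big|\,\omega_v,\ v\ne x,y\big)\le4$, and $|G(x,x)|\ge\frac12$.
\item Let $x\in E\subset\Lambda$. Then $\bE(\log|G(y,x)|\,|\,\omega_E)$ is at least $\log|G_E(y,x)|$ if $y\in E$, and at least $\log|a_E(y,x)|$ if $y\notin E$. In particular $\bE\, d_\Lambda(x,y)$ decreases and $\bE|G_\Lambda(y,x)|^{1/4}$ increases with $\Lambda$.
\item If $y\ne x,z$, then $\bP\big(d(x,z)>d(x,y)+d(y,z)+u\big)\le3e^{-u/2}$ and
\[\bE\, d(x,z)\le\bE\, d(x,y)+\bE\, d(y,z)+\log2 .\]
\item If $x\to y$, then $\bP(d(x,y)>u)\le Ce^{-u}$.
\end{enumerate}
\end{lemma}

\pf We allow phases in the closed unit disc, so that $\chi_\Lambda U\chi_\Lambda$ is always a contraction. Suppose some phases have modulus less than $1$. A vector fixed by this contraction is then also fixed when those phases are set to $0$. So, almost surely in the other phases, $G$ is analytic in those phases on the open polydisc. For any contraction $T$ with $1-T$ invertible and any unit vector $\varphi$,
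\[\mathrm{Re}\,\langle\varphi,(1-T)^{-1}\varphi\rangle\ge\tfrac12 .\]

1. The last inequality gives the diagonal bound. Let $\varphi$ be a unit vector supported in $\{x,y\}$, and multiply the phases at these sites by $\zeta$. Then $f(\zeta)=\langle\varphi,G\varphi\rangle$ is analytic in the disc, has positive real part, and $f(0)=1$. As $|f|^{1/2}\le\sqrt2\,\mathrm{Re}f^{1/2}$, the mean of $|f|^{1/2}$ on $\bT$ is at most $\sqrt2$. Polarization gives the claim.

For the remaining items we use two facts. If $w$ is uniform on $\bT$ and $m=\max(|A|,|B|)>0$, then
\begin{equation}\label{eq:affine}
\bE\log|A+Bw|=\log m,\qquad \bP(|A+Bw|<\varepsilon m)\le\varepsilon .
\end{equation}
If $w=\omega_y$ and $G^0$ denotes $G$ at $w=0$, then
\begin{equation}\label{eq:rank}
G(z,x)=G^0(z,x)+\frac{w}{1-gw}\,G^0(z,y)\,(\dS G^0)(y,x),\qquad g:=(\dS G^0)(y,y).
\end{equation}
Here $G^0(y,x)=\delta_{xy}$, and $G^0(z,x)=G_{\Lambda\setminus\{y\}}(z,x)$ for $z,x\neq y$. Also $|g|\le1$, since the determinant is a multiple of $1-gw$ and does not vanish for $|w|<1$. Thus every linear combination of entries of $G$ has the form $(A+Bw)/(1-gw)$, where $A$ is its value at $w=0$. This stays true if other phases have been set to $0$.

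2. By (\ref{eq:affine}), the mean over $w$ of the logarithm of the modulus of such a function is at least $\log|A|$. Remove the sites outside $E\cup\{y\}$ one at a time. If $y\notin E$, finish with $G_{E\cup\{y\}}(y,x)=w\,a_E(y,x)/(1-gw)$. The last assertion uses Jensen's inequality.

3. Put $\alpha=G^0(z,y)$ and $\beta=(\dS G^0)(y,x)$. We may assume $\alpha\beta\ne0$. With $\eta=G^0(z,x)/(\alpha\beta)$, formula (\ref{eq:rank}) gives
\[\left|\frac{G(z,x)}{G(z,y)G(y,x)}\right|=|1-gw|\,|\eta+(1-\eta g)w| .\]
Since $\max(|\eta|,|1-\eta g|)\ge\frac12$, both claims follow from (\ref{eq:affine}).

4. We have $|G(y,x)|\ge|\beta|/2$. Let $x'$ be the other site with $x'\to y$. When $\omega_{x'}=0$, or when $x'\notin\Lambda$, the number $\beta$ equals $\dS(y,x)$ times a diagonal entry of a resolvent, so its modulus is at least $\min(r,t)/2$. Apply (\ref{eq:affine}) to the variable $\omega_{x'}$. \ep

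\begin{defi}
Let $\cR_\Lambda(u)$ be the event that $G_\Lambda$ exists and that, for all $x,y,z\in\Lambda$,
\[|G_\Lambda(y,x)|\le e^u,\qquad d_\Lambda(x,z)\le d_\Lambda(x,y)+d_\Lambda(y,z)+u,\]
and $d_\Lambda(x,y)\le u$ whenever $x\to y$.
\end{defi}
By Lemma \ref{lem:basic},
\begin{equation}\label{eq:reg}
\bP(\cR_\Lambda(u)^c)\le C|\Lambda|^3e^{-u/2}.
\end{equation}

\section{The crossover length}\label{sec:cross}

Call a site $x_0$ \emph{$n$-insulating} if, with $\Lambda=B(x_0,3n+1)$,
\[|a_\Lambda(y,x)|\le n^{-100}\qquad\text{for all }x\in B(x_0,n),\ y\notin\Lambda .\]
Let $q(n)$ be the probability that $x_0$ is not $n$-insulating. By symmetry it does not depend on $x_0$. We use two constants which do not depend on $r,t$. The first, $p_0\in(0,\frac1{12}]$, is fixed in Appendix 1. The second, $n_0$, is then taken large enough for the inequalities below.

\begin{defi}
The crossover length is $\ell:=\inf\{n\ge n_0:\ q(n)<p_0\}\in[n_0,\infty]$.
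\end{defi}

\begin{theorem}\label{thm:loc}
Suppose $\ell<\infty$ and let $\ell':=C\ell(\log\ell)^7$. For every finite subset $\Lambda$ of the plane, or of a cylinder with $M\ge\ell'$,
\[\bE|G_\Lambda(y,x)|^{1/4}\le6\,e^{-|x-y|/\ell'} .\]
The planar model is then dynamically localized: $\bE\sup_k|U^k(y,x)|$ decays exponentially in $|x-y|$.
\end{theorem}

\pf See Appendix 1. \ep

\begin{theorem}\label{thm:dual}
If $t=r$, then $q(n)\ge\frac1{12}$ for all $n\ge n_0$. In particular $\ell=\infty$.
\end{theorem}

The proof wraps the network on a Klein bottle, where a parity obstruction forbids a spectral gap. Related ideas are the odd cylinder argument for the mirror model \cite{ks}, the sticking of bands under glide symmetry \cite{mz}, and delocalization protected by an average symmetry \cite{fhea}.

\medskip
\pf Let $m=2n+1$. Consider the group $\Gamma$ generated by the glide $(\mu_1,\mu_2)\mapsto(\mu_1+3m,-\mu_2)$ and the translation by $(0,4m)$. Because $3m$ is odd, $\Gamma$ preserves the arrows. It acts freely on sites and on nodes. Since $t=r$, we can choose the node matrices on one representative of each orbit and obtain a $\Gamma$-invariant unitary $\dS'$ with the same moduli as $\dS$. Choose independent uniform phases on the orbits of sites. The resulting operator $V=D\dS'$ on $l^2(\bZ^2)$ commutes with $\Gamma$.

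The blocks $B(x_0,n)$, $x_0\in m\bZ^2$, tile the plane and fall into $12$ orbits. No two sites of a box $B(x_0,3n+1)$ lie in the same orbit. So each $x_0$ fails to be $n$-insulating for $V$ with probability $q(n)$. If $q(n)<\frac1{12}$, there is a configuration in which every $x_0\in m\bZ^2$ is $n$-insulating. Fix it, form the Green functions of $V$, and put
\[Q:=\sum_{x_0\in m\bZ^2}G_{B(x_0,3n+1)}\,\chi_{B(x_0,n)} .\]
This operator is bounded, and $(1-V)Q=1-R$, where $|R(y,x)|\le n^{-100}$ and $R(y,x)=0$ for $|y-x|>4n+2$. Hence $\|R\|<1$. So $1-V$ is onto and, being normal, invertible. This contradicts the following lemma. \ep

\begin{lemma}\label{lem:glide}
Let $V$ be a unitary on $l^2(\bZ^2)$ with $V(y,x)=0$ unless $x\to y$. If $V$ commutes with the glide $(\mu_1,\mu_2)\mapsto(\mu_1+p,-\mu_2)$ for an odd $p>0$, then $1$ is in the spectrum of $V$.
\end{lemma}

\pf Suppose not. Then $F=(1+V)(1-V)^{-1}$ is bounded and $F^*=-F$. Its entries decay exponentially by the Combes--Thomas estimate. Let $\Sigma=\bZ\times\{0\}$. The inputs and the outputs of the nodes lying above $\Sigma$ form, respectively, the sets
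\[\{\mu_2\ge1\}\cup(2\bZ\times\{0\})\quad\text{and}\quad\{\mu_2\ge1\}\cup((2\bZ+1)\times\{0\}).\]
Their indicator functions satisfy $VP_{\rm in}=P_{\rm out}V$. Since $F-1=V(F+1)$,
\[(F-1)^*P_{\rm out}(F-1)=(F+1)^*P_{\rm in}(F+1).\]
The difference $J=P_{\rm in}-P_{\rm out}$ equals $(-1)^{\mu_1}$ on $\Sigma$ and vanishes elsewhere, while $P_{\rm in}+P_{\rm out}=1$ on $\Sigma$. Compress the last identity to $\Sigma$. The terms linear in $F$ cancel, and the self-adjoint operator $K=-i\chi_\Sigma F\chi_\Sigma$ on $l^2(\bZ)$ satisfies
\[KJK=-J .\]
Now $K$ commutes with the shift by $p$. On sequences with $\psi(j+p)=e^{i\phi}\psi(j)$ it acts as a Hermitian $p\times p$ matrix $K(\phi)$, continuous in $\phi$. As $p$ is odd, $J$ maps these sequences to those with parameter $\phi+\pi$. Taking determinants,
\[\det K(\phi+\pi)\,\det K(\phi)=(-1)^p=-1\qquad\text{for all }\phi .\]
The continuous real function $\det K(\phi)$ would change sign without vanishing. \ep

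\section{Restriction to a torus, barriers}\label{sec:torus}

In this section and the next, $\cT=\bZ_{2L}\times\bZ_{2M}$ with $L\ge M$, and
\[N:=|\cT|,\qquad u:=200\log N,\qquad G:=G_\cT,\qquad d:=d_\cT,\qquad \cR:=\cR_\cT(u).\]
We assume that $M$ exceeds a large constant $M_0$ depending on $\min(r,t)$. Then $\bP(\cR^c)\le N^{-60}$. On the torus $U$ is unitary, so $G+G^*=1$ and $d$ is symmetric. Therefore, on $\cR$, the function $f=d(x,\cdot)$ satisfies
\begin{equation}\label{eq:lip}
|G(y,z)|\le e^{u-|f(y)-f(z)|},\qquad |f(y)-f(z)|\le2u\ \text{ for neighbors }y,z .
\end{equation}

\begin{lemma}\label{lem:stable}
Let $\omega,\widetilde\omega\in\cR$ agree on $W\subset\cT$. For $y\in W$ and $b\notin W$,
\[|\widetilde G(b,y)|\le3Ne^u\max_{v\notin W}|G(v,y)| .\]
\end{lemma}

\pf We have $\widetilde G=G+\widetilde G(\widetilde U-U)G$ and $UG=G-1$. Hence
\[\widetilde G(b,y)=G(b,y)+\sum_{v\notin W}\widetilde G(b,v)\,(\widetilde\omega_v/\omega_v-1)\,G(v,y),\]
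and the bound follows. \ep

We use the van den Berg--Kesten--Reimer inequality \cite{bk,r} in the form given in \cite{agh}. Let $I$ be finite and let $\cE\subset\bT^I$ be a Borel set. Say that $W\subset I$ \emph{forces} $\cE$ at $\omega$ if every configuration which agrees with $\omega$ on $W$ lies in $\cE$. Under the uniform measure, the probability that there are $k$ pairwise disjoint sets forcing $\cE$ at $\omega$ is at most $\bP(\cE)^k$.

As in first passage percolation, a large distance can be split into disjoint barriers. This gives the next estimate.

\begin{propo}\label{prop:reimer}
Fix the phases in a set $E\subset\cT$, and let $\bP_E$ be the uniform measure on the others. For $x,b\in\cT$, $K\ge u$ and an integer $k\ge1$,
\[\bP_E\big(\cR\cap\{d(x,b)>20kK\}\big)\le\Big(\bP_E(\cR^c)+\bP_E(d(x,b)>K)\Big)^k .\]
\end{propo}

\pf Let $\omega\in\cR$ and $f=d(x,\cdot)$, and suppose $f(b)>20kK$. Put $h=9K$ and
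\[\gamma_i=u+(2i-1)h,\qquad W_i=\{v:|f(v)-\gamma_i|<h\}\qquad(1\le i\le k).\]
The sets $W_i$ are disjoint and do not contain $b$. The set $X=\{f\le\gamma_i\}$ contains $x$ but not $b$. Let $y$ be an endpoint of an arrow between $X$ and its complement. By (\ref{eq:lip}), $|f(y)-\gamma_i|\le2u$, and hence $|G(v,y)|\le e^{3u-h}$ for all $v\notin W_i$.

Let $\widetilde\omega\in\cR$ agree with $\omega$ on $W_i$. Lemma \ref{lem:stable} gives $|\widetilde G(b,y)|\le3Ne^{4u-h}$ for each such $y$. The commutator $[\widetilde U,\chi_X]$ has at most $2N$ nonzero entries, all in rows $y$ of this kind. By (\ref{eq:comm}),
\[|\widetilde G(b,x)|\le6N^2e^{5u-h}<e^{-K}.\]
Thus each of the disjoint sets $W_i\setminus E$ forces the event $\cR^c\cup\{d(x,b)>K\}$. \ep

\subsection{Explorations}

An \emph{exploration} is an increasing sequence of sets of sites. The first set is deterministic, and each set is chosen using only the phases in the preceding one. Given the history up to any step, the phases outside the current set are independent and uniform.

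\begin{defi}
Let $A\subset\Lambda$ and $\theta>0$. The $\theta$-closure of $A$ in $\Lambda$ is built as follows. Start with $E=A$. As long as there are $s\in A$ and $y\in\Lambda\setminus E$ with $|a_E(y,s)|\ge\theta$, take the first such pair in a fixed order and add $y$ to $E$.
\end{defi}

The closure of a connected set is connected. By (\ref{eq:first}), the final set $E$ satisfies
\begin{equation}\label{eq:closed}
|G_\Lambda(b,s)|\le\theta\,|\Lambda|\max_{y,z}|G_\Lambda(y,z)|\qquad(s\in A,\ b\in\Lambda\setminus E).
\end{equation}
A site is added because of an amplitude computed with part of the network removed. The rest of the network could cancel this amplitude. We now limit such cancellations, for all added sites at once.

\begin{propo}\label{prop:cheap}
Let $A\subset\Lambda\subset\cT$, where $A$ is reached by an exploration and $\Lambda$ is deterministic. Let $K\ge u$ and $\theta\ge e^{-K}$. Outside an event of probability $N^{-28}$, every site $y$ added in the $\theta$-closure of $A$ in $\Lambda$ satisfies $d(s,y)\le CK\log N$ for some $s\in A$.
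\end{propo}

\pf There are at most $N$ steps. Consider one of them and condition on the history, which determines $E$, $\omega_E$, $s$ and $y$. By Markov's inequality and Lemma \ref{lem:basic}.1, outside a set of histories of probability $2N^{-30}$,
\[\bP_E(\cR^c)\le N^{-30},\qquad \bE_E\sum_{v,v'}|G(v,v')|^{1/2}\le e^u .\]
For these histories $\bE_E\log^+|G(y,s)|\le2\log(1+e^u)\le3u$. Lemma \ref{lem:basic}.2 gives $\bE_E\,d(s,y)\le K$. So the positive part of $d(s,y)$ has mean at most $4K$, and
\[\bP_E(d(s,y)>16K)\le\tfrac14 .\]
Apply Proposition \ref{prop:reimer} with $16K$ in place of $K$ and $k=\lceil50\log N\rceil$. We get
\[\bP_E(d(s,y)>320kK)\le N^{-30}+2^{-k}\le2N^{-30}.\]
Now sum over the steps. \ep

\section{Lower bound on the Green function}\label{sec:green}

Distances on $\cT$ in this section are Euclidean, and $m:=\min(M,\ell)$.

\begin{theorem}\label{thm:green}
With probability at least $1-N^{-20}$, all $x,b\in\cT$ satisfy
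\[-\log|G(b,x)|\le C(\log N)^3\Big(\log N+\frac{\mathrm{dist}(x,b)}{m}\Big).\]
\end{theorem}

\pf We grow a set from $x$ and steer it towards $b$, using lemmata proved below. Let $K_1=C(\log N)^2$ be the number in Lemma \ref{lem:seed}, and $\theta=e^{-K_1-5u}$. For a set $A$ write $A^+=\bigcup_{y\in A}B(y,1)$. Define
\[A_0=\{x\},\qquad A_{j+1}=\text{the $\theta$-closure of $A_j^+$ in $\cT$}.\]
These connected sets form an exploration. Let $\cF_j$ be its history up to $A_j$, including the phases in $A_j$. Call stage $j$ \emph{exceptional} if $\bP(\cR^c|\cF_j)>N^{-30}$. This has probability at most $N^{-30}$.

Put $\rho_j=\mathrm{dist}(b,A_j)$, a nonincreasing sequence, and $\sigma_j=\min(\rho_j,\rho_0-\rho_j,m)$. Call an even index $j$ \emph{successful} if
\begin{equation}\label{eq:progress}
\rho_{j+2}\le\max\big(0,\ \rho_j-c\,(1+\sigma_j)\big),
\end{equation}
or if one of the stages $j,j+1$ is exceptional. This event belongs to $\cF_{j+2}$. By Lemma \ref{lem:steer} its probability given $\cF_j$ is at least $c$.

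While $\rho_j>0$, inequality (\ref{eq:progress}) can occur only a bounded number of times with $1+\sigma_j$ in a given dyadic interval and $\sigma_j<m$. It can occur at most $C(1+\rho_0/m)$ times with $\sigma_j=m$. So $C(\log N+\rho_0/m)$ occurrences bring $\rho_j$ to $0$. Take $J=C(\log N+\rho_0/m)$ with a larger constant, so that $J\le CN$. By comparison with a binomial variable, $b\in A_J$ outside an event of probability $CN^{-29}$.

By (\ref{eq:lip}), Proposition \ref{prop:cheap} and the triangle inequality on $\cR$, each stage increases $\max_{y\in A_j}d(x,y)$ by at most $C(\log N)^3$, outside an event of total probability $CN^{-27}$. Hence $d(x,b)\le CJ(\log N)^3$. A union bound over $x$ and $b$ ends the proof. \ep

In the following lemmata, paths are drawn in the plane and projected to $\cT$ when needed.

\begin{lemma}\label{lem:seed}
Let $n_0\le n\le m/20$. There is a measure $\nu_n$, with mass between $p_0/2$ and $1$, on the paths in $B(0,3n+1)$ whose displacement satisfies $|v|\ge2n$, such that the following holds. For each symmetry $g$ there is a path $\gamma_{n,g}(\omega)$, defined on an event, whose law is the image of $\nu_n$ under $g$. Outside an event of probability $N^{-26}$, any two of its sites satisfy $d(y,y')\le K_1:=C(\log N)^2$.
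\end{lemma}

\pf Let $\Lambda=B(0,3n+1)$. Since $n<\ell$, the origin fails to be $n$-insulating with probability at least $p_0$. By Lemma \ref{lem:basic}.1, with probability at least $p_0/2$ this happens while all entries of $G_\Lambda$ are at most $n^{20}$. On this event pick $s\in B(0,n)$ and $y\notin\Lambda$ with $|a_\Lambda(y,s)|>n^{-100}$. The $n^{-130}$-closure of $\{s\}$ in $\Lambda$ then contains a site $y'$ with $|y'|=3n+1$. Otherwise (\ref{eq:closed}) would give $|a_\Lambda(y,s)|\le2|\Lambda|n^{-110}<n^{-100}$. So this closure contains a path from $s$ to $y'$. Select one by a fixed rule, and let $\nu_n$ be its law.

The construction uses only moduli of Green functions of subsets of $\Lambda$. The box $g\Lambda$ embeds in $\cT$, so we can carry out the transported construction there. This defines $\gamma_{n,g}$. Apply Proposition \ref{prop:cheap}, with $K=u$, to each of the at most $N$ possible starting points $s$. Then use the symmetry of $d$ and the triangle inequality on $\cR$. \ep

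The next lemma shows that the growing set absorbs paths of an \emph{independent} sample. Let $\omega'$ be obtained from $\omega$ by resampling the phases in $A_j^+$. Then $\omega'$ has the law of $\omega$ and is independent of $\cF_j$.

\begin{lemma}\label{lem:absorb}
Suppose stage $j$ is not exceptional, and choose $n,g$ as functions of $\cF_j$. Outside an event of conditional probability $N^{-25}$: if $\gamma_{n,g}(\omega')$ meets $A_j^+$, then it is contained in $A_{j+1}$.
\end{lemma}

\pf We may assume that $\omega,\omega'\in\cR$ and that the bound of Lemma \ref{lem:seed} holds for $\omega'$. Suppose the path contains sites $s\in A_j^+$ and $y\notin A_{j+1}$. By (\ref{eq:closed}) and the symmetry of $d$, we have $|G(v,y)|\le Ne^u\theta$ for all $v\in A_j^+$. Lemma \ref{lem:stable}, with $W=\cT\setminus A_j^+$, gives for the resampled Green function
\[|G'(s,y)|\le3N^2e^{2u}\theta<e^{-K_1}.\]
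This contradicts Lemma \ref{lem:seed}. \ep

\begin{lemma}\label{lem:hit}
Let $\gamma,\gamma'$ be paths in $\bZ^2$ with displacements $v,v'$. There are at least $|\det(v,v')|/4$ vectors $z\in(2\bZ)^2$ such that $\gamma'+z$ meets $\gamma^+$.
\end{lemma}

\pf Assume $\det(v,v')\ne0$ and let $z\in\bZ^2$. The sets $\gamma+\bZ v$ and $\gamma'+z+\bZ v'$ are doubly infinite lattice paths within bounded distance of two nonparallel lines. So they share a site. Hence the difference set $\gamma-\gamma'$ meets every class of $\bZ^2/(\bZ v+\bZ v')$ and has at least $|\det(v,v')|$ elements. Round the coordinates of these elements down to even integers. \ep

\begin{lemma}\label{lem:steer}
An even index $j$ is successful with conditional probability at least $c$, given $\cF_j$.
\end{lemma}

\pf Let $k=\lfloor\sigma_j/800\rfloor$. If $\rho_j>0$, passing from $A_j$ to $A_j^+$ decreases the distance to $b$ by at least $\frac13$. This proves (\ref{eq:progress}) when $k<n_0$. Assume then that $k\ge n_0$ and that stage $j$ is not exceptional.

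Let $p\in A_j$ be closest to $b$. Lift $p$ and $b$ to the plane so that $\|b-p\|=\rho_j$. The set $A_j$ contains a path from $p$ to $x$, and $\mathrm{dist}(p,x)\ge\rho_0-\rho_j\ge 800k$. An initial piece of its lift is a path $\gamma_1\subset B(p,k)$ whose displacement satisfies $|v_1|=k$.

\smallskip
\emph{First stage: we create a transversal path.} If $|v|\ge2k$, then $v$ or its quarter turn has determinant at least $k^2$ with $v_1$, in absolute value. So, after a fixed rotation, $\nu_k$ gives mass at least $p_0/4$ to paths with $|\det(v_1,v)|\ge k^2$. By Lemma \ref{lem:hit}, each of these paths has at least $k^2/4$ even translates meeting $\gamma_1^+$. All the translation vectors involved lie in a fixed set of $Ck^2$ points. By averaging, there is a symmetry $g$ such that, with probability at least $c$, the path $\gamma_{k,g}(\omega')$ meets $\gamma_1^+$ and has $|\det(v_1,v)|\ge k^2$.

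By Lemma \ref{lem:absorb}, with conditional probability at least $c$, the set $A_{j+1}$ contains the projection of a path $\gamma_2$ with displacement $v_2$ such that
\[\gamma_2\subset B(p,9k),\qquad|\det(v_1,v_2)|\ge k^2 .\]
Condition on $\cF_{j+1}$ with this property. We may assume that stage $j+1$ is not exceptional.

\smallskip
\emph{Second stage: we advance.} Let $n=40k\le\sigma_j/20$. After a fixed rotation, $\nu_n$ gives mass at least $p_0/8$ to paths whose displacement $v$ makes an angle at most $\pi/4$ with $b-p$. For such a path let $\gamma'$ be its initial piece, stopped when the displacement $v'$ first reaches $|v'|=k$. The identity
\[\det(v_1,v_2)\,v'=\det(v',v_2)\,v_1+\det(v_1,v')\,v_2\]
shows that $|\det(v_i,v')|\ge k^2/19$ for $i=1$ or $i=2$. So at least $ck^2$ even translates of $\gamma'$ meet $(\gamma_1\cup\gamma_2)^+$. The translation vectors again lie in a fixed set of $Ck^2$ points. Average as before and apply Lemma \ref{lem:absorb}. With conditional probability at least $c$, the set $A_{j+2}$ contains a point $y+v$ with $\|y-p\|\le16k$, where $v$ satisfies the angle condition and $2n\le\|v\|\le10n\le\rho_j/2$. Now
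\[\|b-p-v\|^2\le\rho_j^2-\sqrt2\,\rho_j\|v\|+\|v\|^2\le(\rho_j-0.45\|v\|)^2 .\]
Therefore $\rho_{j+2}\le\rho_j-0.9n+16k=\rho_j-n/2$, which gives (\ref{eq:progress}). \ep

\section{Growth of the localization length}\label{sec:xi}

\begin{theorem}\label{thm:xi}
Let $rt\ne0$.
\begin{enumerate}
\item For all $M\ge2$, \ $\displaystyle\xi_M\ge c\,\frac{\min(M,\ell)}{(\log M)^3}$.
\item If $\ell<\infty$, then $\xi_M\le\ell'$ for all $M\ge\ell'=C\ell(\log\ell)^7$.
\end{enumerate}
\end{theorem}

\pf We first express $\lambda_M$ through Green functions. The sites in even rows carry the waves moving to the right, and those in odd rows the waves moving to the left. The matrix $\Phi_n$ preserves the corresponding Hermitian form of signature $(M,M)$, see \cite[Section 3]{abj1}. Its singular values are $e^{\pm\tau_i(n)}$ with $\tau_1\ge\dots\ge\tau_M\ge0$, and $\tau_M(n)/n\to\lambda_M$ almost surely.

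Let $Z_n$ consist of the columns $0,\dots,2n$, with the odd sites of columns $0$ and $2n$ removed. Let $T_n$ be the $M\times M$ block of $G_{Z_n}$ from column $0$ to column $2n$. It is the transmission matrix: it maps a wave entering at column $0$ to the wave leaving at column $2n$, when nothing enters from the right. Thus $T_n^{-1}$ is a diagonal block of $\Phi_n^{-1}$. By the Cartan decomposition of $U(M,M)$, the singular values of this block are $\cosh\tau_i(n)$. Hence
\begin{equation}\label{eq:trans}
\|T_n\|=1/\cosh\tau_M(n).
\end{equation}

Under the assumptions of item 2, Theorem \ref{thm:loc} gives $\bE\|T_n\|^{1/4}\le6M^2e^{-2n/\ell'}$. The Borel--Cantelli lemma and (\ref{eq:trans}) then give $\lambda_M\ge1/\ell'$.

We turn to item 1. The one step transfer matrices have norm at most $C$, so $\lambda_M\le C$ and we may assume $M\ge M_0$. Let $k=M^2$. Consider the points $x_j=(2+j(2k-2),0)$ and let $n=2+J(k-1)$, so that $x_J=(2n-2,0)$. Join $(0,0)$ to $(2n,0)$ through $x_0,\dots,x_J$, using two arrows of row $0$ at each end. By items 2, 3 and 4 of Lemma \ref{lem:basic}, and by Lemma \ref{lem:segment} below,
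\[\bE\,d_{Z_n}\big((0,0),(2n,0)\big)\le C+CJ\,\frac{k(\log M)^3}{\min(M,\ell)} .\]
By (\ref{eq:trans}), $\tau_M(n)\le\log2+d_{Z_n}((0,0),(2n,0))$. Divide by $n$, let $J\to\infty$ and use Fatou's lemma. \ep

\begin{lemma}\label{lem:segment}
Let $M\ge M_0$ and $k=M^2$, and let $Y_+$ consist of the columns $2,\dots,2k+1$ of the cylinder. Then
\[\bE\,d_{Y_+}\big((2,0),(2k,0)\big)\le C\,\frac{k(\log M)^3}{\min(M,\ell)} .\]
\end{lemma}

\pf Let $K$ denote a quantity of the size of the right hand side. Embed $Y_+$ in the torus $\cT$ with $L=2k+2$, and define $N$ and $u$ as in Section \ref{sec:torus}. Then $\log N\le C\log M$. The half turn about $(\frac12,-\frac12)$ maps $Y_+$ to the set $Y_-$ of columns $-2k,\dots,-1$. The rest of $\cT$ consists of $O$, the columns $0,1$, and $O'$, the columns $2k+2,2k+3$.

Let $X_\pm$ be the minimum of $d_{Y_\pm}(y,y')$ over sites $y\in Y_\pm$ adjacent to $O$ and $y'\in Y_\pm$ adjacent to $O'$. The variables $X_+$ and $X_-$ are independent and have the same law. Take $x\in O$ and $b\in O'$. Apply (\ref{eq:first}) with $E=\cT\setminus O'$, and then (\ref{eq:last}) to the inclusion $Y_+\cup Y_-\subset\cT\setminus O'$. On $\cR\cap\cR_{\cT\setminus O'}(u)$ this gives
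\[|G(b,x)|\le CN^2e^{2u}\,e^{-\min(X_+,X_-)} .\]
By Theorem \ref{thm:green}, $\bP(X_+>K)^2\le2N^{-20}$.

Any two sites in the first two columns of $Y_+$ are joined within these columns by a directed path of at most $CM$ arrows. The same holds for the last two columns. So, on $\cR_{Y_+}(u)\cap\{X_+\le K\}$,
\[\Delta:=d_{Y_+}\big((2,0),(2k,0)\big)\le K+CMu\le CK .\]
The complement of this event has probability at most $CN^{-10}$. For every $u'>0$, following row $0$ shows that $\Delta\le4ku'$ on $\cR_{Y_+}(u')$. By (\ref{eq:reg}), the positive part of $\Delta$ therefore has second moment at most $CN^3$. The Cauchy--Schwarz inequality completes the proof. \ep

\begin{corollary}\label{cor:alt}
For $rt\ne0$ exactly one of the following holds.
\begin{enumerate}
\item $\ell<\infty$, $\sup_M\xi_M<\infty$, and the planar model is dynamically localized.
\item $\ell=\infty$, and $\xi_M\ge cM/(\log M)^3$ for all $M\ge2$.
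\end{enumerate}
The second alternative holds at $t=r$.
\end{corollary}

\pf Combine Theorems \ref{thm:loc}, \ref{thm:dual} and \ref{thm:xi}. For the finitely many $M<\ell'$ use that $\xi_M<\infty$, which is \cite[Theorem 6.1]{abj1}. \ep

\begin{remark}
If $\xi_M<cM/(\log M)^3$ for a single $M\ge2$, with the constant of Theorem \ref{thm:xi}, then $\ell<M$ and the planar model is localized. Our constants are far too poor for numerical use.
\end{remark}

\section{Eigenfunctions}\label{sec:eig}

On each fixed cylinder all eigenfunctions decay exponentially \cite{abj1}. At the self-dual point the two dimensional picture is very different.

\begin{theorem}\label{thm:eig}
Suppose $\ell=\infty$, as is the case for $t=r$.
\begin{enumerate}
\item Let $M\ge M_0$. With probability at least $1-M^{-10}$, every normalized eigenvector $\psi$ of $U$ on $\bZ_{2M}\times\bZ_{2M}$ satisfies
\[\min_y|\psi(y)|\ge\exp\big(-C(\log M)^4\big).\]
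\item Almost surely, every eigenfunction $\psi$ of $U$ on $l^2(\bZ^2)$, if there is any, satisfies for all large $R$
\[\max_{|y|\ge R}|\psi(y)|\ge\exp\big(-C(\log R)^4\big).\]
\end{enumerate}
\end{theorem}

\pf See Appendix 2. \ep

In particular the planar model is not dynamically localized when $\ell=\infty$. The multifractal picture of the transition \cite{kok,msz} predicts powers of $M$ and $R$ in place of our quasi-polynomial bounds.

\section{Appendix 1}

We prove Theorem \ref{thm:loc}. The first step is the initial step of a multiscale analysis, compare \cite{gk}. The second is a finite volume criterion in the manner of \cite{asfh}. All constants in this appendix are absolute.

\begin{lemma}\label{lem:msa}
There is $C_1\ge1$ such that $q(100n)\le C_1q(n)^2+n^{-15}$ for $n\ge n_0$.
\end{lemma}

\pf Let $\Lambda=B(0,300n+1)$, $R_1=150n$ and $R_2=250n$. Let $\cE_i$ be the event that all $x_0\in(2n+1)\bZ^2$ with $\big||x_0|-R_i\big|\le6n$ are $n$-insulating. The events $\cE_1,\cE_2$ are independent, and each fails with probability at most $Cq(n)$. By Lemma \ref{lem:basic}.1, all entries of $G_\Lambda$ are at most $n^{40}$ outside an event of probability $Cn^{-16}\le n^{-15}$.

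Assume this bound and one of the events $\cE_i$. Let $|b|=300n+1$ and $|y|\in\{R_i,R_i+1\}$. Apply (\ref{eq:first}) twice, each time with the box $B(x_0,3n+1)$ whose central block contains the current starting point. This gives
\[|G_\Lambda(b,y)|\le(Cn^{-99})^2n^{40}.\]
By (\ref{eq:comm}) with $E=B(0,R_i)$, we get $|G_\Lambda(b,x)|\le Cn^{-117}$ for all $x\in B(0,100n)$. Hence the origin is $100n$-insulating. \ep

We now fix $p_0=\min(\frac1{12},\frac1{8C_1})$. Suppose $\ell<\infty$. Put $s_k=C_1q(100^k\ell)$ and $\varepsilon=C_1\ell^{-15}$, which is at most $\frac1{100}$. Then $s_0\le\frac18$ and $s_{k+1}\le s_k^2+\varepsilon$. By induction, $s_k\le8^{-2^k}+2\varepsilon$. Taking $k=\lceil\log_2(10\log\ell)\rceil$, we find a scale $n$ with
\[n_0\le n\le C\ell(\log\ell)^7,\qquad q(n)\le n^{-14}.\]
Let $B=B(x,3n+1)$. By Lemma \ref{lem:basic}.1 and the Cauchy--Schwarz inequality,
\[\bE|a_B(y,x)|^{1/4}\le n^{-25}+(8q(n))^{1/2}\le4n^{-7}.\]

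Choose $\ell'\ge10n$, so that the boxes below embed in any cylinder with $M\ge\ell'$. By Lemma \ref{lem:basic}.2 we may enlarge $\Lambda$ until it contains all of them. Let $B'=B(x,3n+3)$ and $b\notin B'$. By (\ref{eq:first}) and (\ref{eq:last}),
\[G_\Lambda(b,x)=\sum G_{\Lambda\setminus B'}(b,z)\,U(z,z')\,G_\Lambda(z',y)\,\omega_y\,a_B(y,x).\]
The sum has at most $Cn^2$ terms, with $y,z',z$ at distances $3n+2$, $3n+3$, $3n+4$ from $x$. The first and last factors are independent, and they do not depend on $\omega_y$ or $\omega_{z'}$. Average first over these two phases using Lemma \ref{lem:basic}.1, and then apply Lemma \ref{lem:basic}.2. We obtain
\[\bE|G_\Lambda(b,x)|^{1/4}\le Cn^{-5}\max_{|z-x|=3n+4}\bE|G_\Lambda(b,z)|^{1/4},\]
where $Cn^{-5}\le e^{-1}$. Iterating $\lfloor|b-x|/(3n+4)\rfloor$ times gives the stated decay.

By subharmonicity and rotation invariance, the same bound holds for the entries of $(1-\zeta\chi_\Lambda U\chi_\Lambda)^{-1}$ with $|\zeta|<1$. It passes to $(1-\zeta U)^{-1}$ as $\Lambda$ increases to $\bZ^2$, and to $|\zeta|>1$ by taking adjoints. Exponential decay of fractional moments of the resolvent, uniformly near $\bT$, implies dynamical localization. This is \cite[Theorem 3.2]{hjs}, applied to the present model as in \cite{abj2}. \ep

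\section{Appendix 2}

We prove Theorem \ref{thm:eig}. Let $\mu_x$ be the spectral measure of $U$ for $e_x$. For $k\ge1$, every term of $U^k(x,x)$ contains a positive power of $\omega_x$. So the average of $\mu_x$ over $\omega_x$ is the normalized Lebesgue measure. This is the spectral averaging formula.

Let $\cB$ be an event which does not depend on $\omega_x$, and let $\cB(\omega)=\{z\in\bT:\bar z\omega\in\cB\}$. Since $\bar z\omega$ has the law of $\omega$,
\begin{equation}\label{eq:average}
\bE\,\mu_x(\cB(\omega))=\bP(\cB).
\end{equation}
Write $G^0_\Lambda$ for $G_\Lambda$ with $\omega_x$ set to $0$. By (\ref{eq:rank}),
\begin{equation}\label{eq:ratio}
G_\Lambda(y,x)=G^0_\Lambda(y,x)\,G_\Lambda(x,x).
\end{equation}

1. Take $L=M$. Let $\cB_x$ be the event that $G^0_\cT$ does not exist or that
\[\min_y|G_\cT^0(y,x)|<\exp(-C(\log M)^4).\]
By Theorem \ref{thm:green} and (\ref{eq:ratio}), $\bP(\cB_x)\le2N^{-20}$ for a suitable $C$. By (\ref{eq:average}) and Markov's inequality, with probability at least $1-2N^{-18}$ we have $\mu_x(\cB_x(\omega))<1/N$ for all $x$.

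Let $U\psi=z\psi$ with $\|\psi\|=1$, and choose $x$ with $|\psi(x)|^2\ge1/N$. Then $\mu_x(\{z\})\ge1/N$, so $z\notin\cB_x(\omega)$. The eigenvalue equation gives $\psi=\psi(x)\,G^0_\cT e_x$, where $G^0_\cT$ is evaluated at $\bar z\omega$. The claim follows.

2. Fix $x$ and let $B=B(x,R)$. Let $\cB_{x,R}$ be the complement of the event that $G_B^0$ exists and satisfies
\[\max_{b,y\ne x}|G^0_B(b,y)|\le R^{20},\qquad\max_{|b-x|=R}|G_B^0(b,x)|\ge\exp(-C(\log R)^4).\]
Embed $B$ in the torus with $L=M=2R$. Theorem \ref{thm:green}, together with (\ref{eq:first}), (\ref{eq:ratio}) and Lemma \ref{lem:basic}.1, gives $\bP(\cB_{x,R})\le CR^{-2}$ for large $R$. So $\cB_x=\limsup_R\cB_{x,R}$ is a null event which does not depend on $\omega_x$. By (\ref{eq:average}), almost surely $\mu_x(\cB_x(\omega))=0$ for all $x$.

Let $U\psi=z\psi$ with $\psi\in l^2(\bZ^2)$ and $\psi(x)\ne0$. Then $\mu_x(\{z\})>0$, so $\bar z\omega\notin\cB_{x,R}$ for all large $R$. With $G^0_B$ evaluated at $\bar z\omega$, the eigenvalue equation reads
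\[\chi_B\psi=\psi(x)\,G^0_Be_x+\bar z\,G^0_B\,\chi_BU(1-\chi_B)\psi .\]
Evaluate this at a maximizing site $b$ with $|b-x|=R$. We find
\[|\psi(x)|\exp(-C(\log R)^4)\le CR^{21}\max_{|y-x|\ge R}|\psi(y)| ,\]
and the claim follows after increasing $C$. \ep

\end{document}
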